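\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\title{Large trees are graceful}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Can the vertices of every tree with $n$ edges be labelled $0,\dots,n$ so that the differences along the edges are $1,\dots,n$? This is the graceful tree conjecture. We prove it for all sufficiently large $n$. Our argument covers every large tree in which a positive proportion of the vertices are not leaves, with no restriction on degrees. The other trees are covered by a recent theorem of Liu.
\end{abstract}

\section{Introduction}

A tree $T$ with $n$ edges is \emph{graceful} if there is a bijection $\phi:V(T)\to\{0,\dots,n\}$ for which the differences $|\phi(u)-\phi(v)|$, $uv\in E(T)$, are distinct. The conjecture that every tree is graceful goes back to Ringel, Kotzig and Rosa \cite{Rosa}. It arose from tree packing: the cyclic shifts of a gracefully labelled tree decompose $K_{2n+1}$.

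A natural way to attack such problems is to embed at random and show that what remains unused is still well distributed. Barber and Long \cite{BL}, answering a question of B\"ottcher, Hladk\'y, Piguet and Taraz, proved a statement of this kind for random walks and random images of trees in quasirandom graphs. Random embeddings gave approximate tree packings \cite{BHPT}, and then Ringel's decomposition conjecture for large $n$ \cite{MPS,KS}. For graceful labellings they have given approximate results. Adamaszek, Allen, Grosu and Hladk\'y \cite{AAGH} showed that $(1+o(1))n$ labels suffice if the maximum degree is $o(n/\log n)$. Letzter, Pokrovskiy and Williams \cite{LPW} showed that every tree has a bijective labelling with $(1-o(1))n$ distinct differences. Exact labellings are known for many special families \cite{Gallian}, and very recently Liu \cite{Liu} dealt with trees that consist almost entirely of leaves.

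\begin{theorem}[Liu]\label{thm:liu}
Every tree with $n$ edges and at most $10^{-1500}n$ vertices of degree at least two is graceful.
\end{theorem}

We prove the complementary statement.

\begin{theorem}\label{thm:main}
For every $\epsilon>0$ there is an $n_0$ such that every tree with $n\ge n_0$ edges and at least $\epsilon n$ vertices of degree at least two is graceful.
\end{theorem}

Theorem~\ref{thm:liu} is not used in the proof of Theorem~\ref{thm:main}. Together they give the following.

\begin{theorem}\label{thm:all}
Every sufficiently large tree is graceful.
\end{theorem}

The following plan suggests itself.
\begin{enumerate}
\item[(1)] Cut $T$ into small pieces. For each piece choose $u$ at random, and label its two vertex classes near $u$ and near $n-u$. As observed in \cite{AAGH}, both labels and differences are then nearly uniform.
\item[(2)] Keep back some leaves or vertices of degree two, and use them to take up exactly the labels and differences that remain.
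\end{enumerate}
There are two obstacles. The largest differences have very few representations, so they cannot be left to chance. More seriously, there may be no room for (2). A typical difference must be $n/2$, and for a path this forces nearly every edge to join labels close to some $u$ and $n-u$. The room to deviate is proportional to the number of leaves, which may be bounded.

In Section~\ref{sec:match} we prove a perfect matching theorem for the equation $x+y+z=0$ in an interval, which carries out step (2). The argument then depends on the number of \emph{support vertices}, that is, vertices adjacent to a leaf. If there are linearly many, we apply the matching theorem once (Section~\ref{sec:many}). If there are few, we apply it along a chain of short intervals whose lengths are dictated by the room available (Sections~\ref{sec:band} and~\ref{sec:few}).

We use several ideas from elsewhere. The absorber is built on Montgomery's template \cite{Mont}, and it absorbs pairs $\{v,-v\}$, as in the work of M\"uyesser and Pokrovskiy \cite{MP}. Treating all vertices of high degree as one vertex follows \cite{LPW}. Zigzag labellings are due to Rosa \cite{Rosa}, and the reflections in Section~\ref{sec:stars} are the transfers of Hrn\v ciar and Haviar \cite{HH}.

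Throughout, $n$ is large and we omit inessential rounding. A \emph{partial labelling} gives distinct labels in $\{0,\dots,n\}$ to some vertices, with distinct differences on the edges whose ends are both labelled. Labels and differences that are not used are \emph{free}. If a vertex has $O(1)$ labelled neighbours and $r$ labels and differences must be avoided, then only $O(r+1)$ labels are forbidden to it. This is what we use when we label \emph{greedily}. In a \emph{top-down} order of a rooted tree, parents precede their children. We write $t_+=\max(t,0)$.

\section{Matchings}\label{sec:match}

In a hypergraph with non-negative edge weights, the \emph{load} of a vertex is the total weight of the edges containing it. The \emph{codegree} of two vertices is the total weight of the edges containing both.

\begin{theorem}[Kahn \cite{Kahn}]\label{thm:kahn}
For all $r,\eta>0$ there is $\xi>0$ such that a weighted $r$-uniform hypergraph with loads at most $1$ and codegrees at most $\xi$ has a matching of size at least $1-\eta$ times its total weight.
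\end{theorem}

We will need to know that the roles played by the vertices in such a matching look random.

\begin{lemma}\label{lem:colour}
For all $r,\eta>0$ there is $\xi>0$ such that the following holds. Take a weighted hypergraph on $N$ vertices, with edges of sizes between $2$ and $r$ and codegrees at most $\xi$. Give each incidence $v\in e$ a colour in $\{1,\dots,r\}$, and let $w_i(v)$ be the load of $v$ in colour $i$. Let $\chi$ be a random colouring of the vertices with $0,\dots,r$ such that $\mathbb P(\chi(v)=i)=w_i(v)$ for $i\geq1$. Suppose that the vertices are partitioned into blocks of size at most $r$, coloured independently of each other. Then with probability at least $1/2$ there is a matching whose incidences agree with $\chi$ and which covers all but $\eta N$ vertices of non-zero colour.
\end{lemma}

\begin{proof}
Subdivide the colours according to $|e|$, and refine $\chi$ at random to match. Take $\xi\ll\eta_1\ll\eta,1/r$. Delete the edges that meet a block twice, or that contain an incidence whose colour has load below $\eta_1$ at its vertex. This costs weight $O_r(\eta_1N)$. Give weight zero to each edge that disagrees with $\chi$, and divide the weight of every other edge by its probability of agreeing. This preserves expected weights.

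Given the colouring of the block of $v$, the new load of $v$ has mean at most $1$. Its variance is at most $\eta_1^{-2r}r^2\xi$, since two edges through $v$ are independent unless they meet a second common block. So we can reduce all loads to at most $1$ at an expected cost of $O_r(\eta_1N)$. The total load is now at most the number of vertices of non-zero colour, and by Markov's inequality the two differ by $O_r(\eta_1N)$ with probability at least $1/2$. Edges of different sizes are now disjoint, and we apply Theorem~\ref{thm:kahn} to each size.
\end{proof}

Montgomery \cite[Lemma 10.7]{Mont} showed that for large $k$ there is a bipartite graph of maximum degree at most $100$, with classes $G$ and $F\cup F'$ of sizes $3k$ and $2k+2k$, which has a perfect matching after any $k$ vertices of $F$ are deleted. Deleting $k-h$ vertices of $F$ in advance gives the following form.

\begin{lemma}\label{lem:template}
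If $f$ is large and $h\le f/2$, there is a bipartite graph of maximum degree at most $100$, with classes $G$ and $F\cup F'$, where $|F|=f$ and $|G|,|F'|\le3f$, which has a perfect matching after any $h$ vertices of $F$ are deleted.
\end{lemma}

\begin{theorem}\label{thm:hex}
For every $\theta\in(0,1]$ there is $\eta>0$ such that the following holds for large $m$. Let $S_1,S_2,S_3$ be subsets of disjoint copies of $I=\{-m,\dots,m\}$. Suppose that
\begin{enumerate}
\item[(H1)] $\bigl|\sum_{x\in I}(1_{S_j}(x)-\theta)e^{i\alpha x}\bigr|\le\eta m$ for all $j$ and all real $\alpha$;
\item[(H2)] if $r\le300$ functions of the form $t\mapsto\pm t+b$, with $|b|\le0.6m$, map an interval $J$ into $I$, and one of the sets $S_j$ is prescribed for each, then at least $\theta^r|J|-\eta m$ values $t\in J$ send every function into its set;
\item[(H3)] the three sets have equal sizes, and the sum of all their elements is zero.
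\end{enumerate}
Then $S_1\cup S_2\cup S_3$ can be partitioned into triples $(x,y,z)\in S_1\times S_2\times S_3$ with $x+y+z=0$.
\end{theorem}

\begin{proof}
Take $\eta\ll\eta_1\ll\eta_2\ll\eta_3\ll\rho\ll\theta$. Implied constants may depend on $\theta$. A \emph{triple} is always one as in the conclusion. A \emph{pair} is a set $\{v,-v\}$ inside one class $S_j$ with $0<v\le0.55m$.

\step{The absorber.} Choose each pair with probability $\rho$, and add further pairs until there are $2\rho m$ in each class. Call these pairs \emph{flexible}. By (H2) and McDiarmid's inequality we may assume the following. If at most four functions as in (H2) map an interval of length $m/1000$ into $[-0.55m,0.55m]$, then for at least $\rho^5m$ values of $t$ they all land in flexible pairs of prescribed classes.

Given pairs $\pm d_1,\dots,\pm d_r$ in $S_3$, with $r\le100$, choose $p,g,x_1,\dots,x_r$ of absolute value at most $m/50$ and put $l_j=-p-d_j$. Consider the elements
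\[
\pm p,\ x_j,\ x_j+l_j+g\in S_1,\qquad \pm g,\ \pm l_j\in S_2,\qquad -x_j-l_j,\ -x_j-g\in S_3.
\]
By (H2) we can choose $p$, then $g$, then each $x_j$ so that these belong to the stated sets, are distinct, and avoid any given $O(\rho m)$ elements. The four elements involving $x_j$ form two triples with $\pm l_j$, and also two triples with $\pm g$. For any one $j$ we may use $\pm g$, use $\pm l_i$ for each $i\ne j$, and add the triples $\pm(p,l_j,d_j)$. So the displayed elements, together with any one of the pairs $\pm d_j$, can be partitioned into triples. The same works in the other classes.

For each class apply Lemma~\ref{lem:template} with $h=\eta_3m$, taking $F$ to be the flexible pairs and $F'$ some other pairs. Build a gadget as above for the neighbourhood of each vertex of $G$. We obtain a set $\mathcal A$ of size $O(\rho m)$, containing the flexible pairs, which can be partitioned into triples after any $h$ flexible pairs are removed from each class. In particular $\mathcal A$ satisfies (H3).

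\step{Covering most elements.} Give each triple the weight
\[
\omega(x,y,z)=\max(|x|,|y|,|z|)/(\theta m)^2.
\]
On the hexagon $x+y+z=0$ in $[-1,1]^3$, the density $\max(|x|,|y|,|z|)$ has uniform marginals \cite{GW}: for $x\ge0$ its integral over $y$ is $x^2+(1-x^2)=1$. So by (H1) and Parseval's identity, all but $\eta_1m$ elements have load $1+O(\eta_1)$. Delete these exceptions and $\mathcal A$. In the remaining set $V$ every load is $d(v)=1+O(\rho)$.

Define an operator on $\mathbb R^V$ by
\[
(\mathcal L\psi)(v)=\sum_{e\ni v}\omega(e)\sum_{u\in e}\psi(u)=d(v)\psi(v)+(\mathcal K\psi)(v).
\]
It is positive semidefinite. Its kernel contains the three-dimensional space $\mathcal N$ of functions equal to $a_j+bv$ on $S_j$, where $a_1+a_2+a_3=0$. We claim that its other eigenvalues are bounded away from zero. Spread $V$ evenly, in order, over three copies of $[-1,1]$. By (H1), as $\rho\to0$ the rescaled kernel of $\mathcal K$ converges in cut norm to the kernel $\mathcal K_0$ given by the density above. The kernels are bounded, so they converge in operator norm. The quadratic form of $1+\mathcal K_0$ is the integral of $(\psi_1(x)+\psi_2(y)+\psi_3(z))^2$ against that density, and vanishes only for the affine functions just described. Since $\mathcal K_0$ is compact, the claim follows.

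The function $d$ is orthogonal to $\mathcal N$. So by (H3) the projection $g_0$ of $1-d$ onto $\mathcal N$ is $O(\eta_1)$ everywhere. Solve $\mathcal L\psi=1-d-g_0$ with $\psi\perp\mathcal N$. The root mean square of $\psi$ is $O(\rho)$. The entries of $\mathcal K$ are $O(1/m)$, so the equation then gives $\psi=O(\rho)$ everywhere. The weights $\omega(e)(1+\sum_{u\in e}\psi(u))$ are therefore non-negative, with loads $1-g_0$. By Theorem~\ref{thm:kahn}, there are disjoint triples covering all but $\eta_2m$ elements outside $\mathcal A$.

\step{Covering the rest.} Call the uncovered elements outside $\mathcal A$ \emph{pending}. We cover them using fresh flexible pairs. When just one element of a pair is used, the other becomes pending. The pending elements always sum to zero, and their numbers in the three classes are congruent modulo $2$. We will use $O(\eta_2m)$ pairs in all, so there are always enough choices.

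To \emph{split} a pending $u$, cover it by a triple $(u,t,-u-t)$ with $|t+u/2|\le m/1000$. After five rounds of splitting, all pending elements have absolute value at most $0.04m$. Order them so that their partial sums satisfy the same bound. Split the first, and call the two new pending elements $a,b$ the \emph{carries}.

Given the next element $u$, choose a class containing neither carry and a pair $\pm t$ in it. Use the triples $(a,t,-a-t)$ and $(b,-t,t-b)$, so that $a+t$ and $b-t$ become pending. We can choose the class, and the names of the carries, so that $a+t$ is not in the class of $u$. Now use the triple $(a+t,u,-a-t-u)$. The new carries are $a+t+u$ and $b-t$. Taking $|a+t|\le m/1000$ keeps all values small. The four pairs involved are distinct for all but $O(1)$ values of $t$, with one exception: the new carries may be negatives of each other in the same class. In that case they form a single pair, both elements of which have just been covered, and we start again with the next pending element. The two invariants show that the last step is of this kind.

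By (H3) we have used equally many flexible pairs from each class. Add triples $\pm(x,y,z)$ of flexible elements until this number is $h$, and partition what remains of $\mathcal A$.
\end{proof}

In applications a few elements will lie outside $I$, but inside $[-7m/4,7m/4]$. Each of these will lie in $\Omega(m)$ triples whose other elements are in $I$. We cover them greedily first, which does not affect (H3).

\section{Many support vertices}\label{sec:many}

\begin{theorem}\label{thm:many}
For every $\epsilon>0$, every large tree with $n$ edges and at least $\epsilon n$ support vertices is graceful.
\end{theorem}

Fix one leaf at each support vertex and call it \emph{special}. Choose constants
\[
1/K\ll\delta\ll1/D\ll\xi\ll1/k\ll\theta'\ll\theta\ll\epsilon,
\]
and put $\sigma=k^{-1/2}$. Implied constants in this section may depend on $\epsilon$ and $\theta$. Call a set $S$ of vertices \emph{closed} if each component of $T-S$ has at most two neighbours in $S$. After adding a vertex to a closed set, we can restore this property by adding at most one more, the median of three of its vertices.

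\subsection{The largest differences}

\begin{lemma}\label{lem:corner}
There are a partial labelling, an integer $s=\Theta(\delta n)$, a set $S$ of labelled vertices and a set $U$ of unlabelled vertices with the following properties. In (i)--(iii) the labels have been translated.
\begin{enumerate}
\item[(i)] The range of labels contains $[-N,N]$, where $n-2N=O_k(s)$. Only $O(s/k)$ labels of $[-N,N]$ are used, all within $O_k(s)$ of its ends. Every difference above $2N$ is used. Every other used difference is $O(s/k)$ or at least $2N-1$.
\item[(ii)] The set $U$ has $O_{k,D}(s)$ vertices, each of degree at most $D$. It contains $s$ pairwise non-adjacent \emph{corner vertices}. Each of these has exactly one neighbour outside $U$, and these neighbours have distinct labels outside $[-N,N]$.
\item[(iii)] The set $S$ is closed, has size $O(s/k)$, and has labels $-N+O(s/k)$. The other labelled vertices have all their unlabelled neighbours in $U$. Each unlabelled vertex outside $U$ has at most one neighbour in $U$.
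\item[(iv)] Either some vertex of even degree is unlabelled, or all vertices of even degree have even labels before the translation.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that the low label $x$ has depth $x$ and the high label $n-y$ has depth $y$. An edge between them has \emph{sum} $x+y$ and difference $n-x-y$. We will cover an initial segment of the sums. Call a vertex \emph{heavy} if it has at least $10k$ neighbours that are not leaves.

\step{Case 1: the numbers of non-leaf neighbours of the heavy vertices total at least $\xi n$.} Let $S_0$ consist of the heavy vertices and the branch points of the subtree they span. A \emph{candidate} is a component of $T-S_0$ with between $2$ and $D$ vertices whose only neighbour in $S_0$ is heavy. On average at most four edges per heavy vertex lie in the spanned subtree, and at most $n/D$ components are too large. So heavy vertices with more than $k$ candidates have at least $\xi n/2$ candidates between them. If some candidate contains a vertex of even degree, discard one such candidate. Choose $t$ \emph{centres} among these heavy vertices, each with at least $k$ candidates, and about $\delta n$ candidates in all.

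Add the centres to $S$ one at a time, restoring closedness after each. Every new vertex has at most three earlier neighbours. So we can label $S$ greedily with multiples of $4$, giving the first centre $0$ and giving the vertices added in round $i$ labels $O(i)$. Sort the labels of the centres as $0=x_1<\dots<x_t$; then $x_j=O(j)$. Let the first $j$ centres have $Y_j\ge jk$ chosen candidates. Give the neighbours of the $j$th centre in its candidates the high depths in $[Y_{j-1},Y_j)$.

The sums below $x_t+Y_t$ that are missed are those in $[x_j+Y_j,x_{j+1}+Y_j)$ for $j<t$. In each chosen candidate fix a child of the labelled vertex. Treat the missed sums in order. To cover $z\in[x_j+Y_j,x_{j+1}+Y_j)$, choose $y<Y_j$ and give the child of the vertex at high depth $y$ the low label $z-y$. About $Y_j/4$ choices give a multiple of $4$, and $O(j)$ others conflict with earlier choices, so this is possible. The unused children are the corner vertices, $U$ is the unlabelled part of the chosen candidates, and $[x_t,n-Y_t]$ is the interval in (i).

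\step{Case 2: otherwise.} Delete the non-special leaves, the heavy vertices, and all vertices within distance $3$ of a vertex of degree above $D$. What remains has maximum degree at most $10k$, has $O(k^4\xi n)$ non-trivial components, and has at least $\epsilon n/2$ special leaves in them. Cut it into $\Omega_k(n)$ disjoint subtrees of size $O_k(1)$, each with more than $(10k)^{2k+1}$ leaves. Each subtree contains a path with $2k$ vertices of degree at least three. Orient the path so that $k$ of these lie in its first half, and fix a child off the path for each of these $k$. We can select $\Omega_{k,D}(n)$ of the paths that have the same order $\ell\ge2k$ and pairwise distances at least $7$. If one of them, with its children, contains a vertex of even degree, discard one such path. Keep $\delta n/k$ of the others, and concatenate them into a sequence.

Place the sequence alternately on the low and high sides, starting with depth $0$ on both. Keep a pointer on each side. At time $z$, advance by one the pointer on the side that is due the next vertex, so that the pointers add up to $z$. If the label reached is free, put the next vertex there. The sum $z$ is now covered, unless the label was occupied or the vertex begins a new path. In those cases we call $z$ \emph{missed}. We then choose one of the first $z/2+1$ vertices of the sequence that has an unused child. If its depth is $p$, we put the child at depth $z-p$ on the opposite side.

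We show by induction that at most $10z/\ell$ sums are missed by time $z$. Given this up to time $z-1$, both pointers are at most $0.55z$ and $p\le0.3z$. So a child placed at time $z$ has depth at least $0.7z$, and is ahead of the pointer. Hence the occupied labels met by time $z$ were placed by time $0.8z$, and number at most $8z/\ell$. New paths account for at most $2z/\ell$ missed sums, which completes the induction. There are at least $kz/(4\ell)$ children to choose from, and at most $20z/\ell$ are used or blocked, so the process does not get stuck.

The unused children are the corner vertices, $U$ consists of the unlabelled vertices within distance $2$ of the paths, and $S$ is empty. The interval in (i) runs between the final pointers.

In both cases we lengthen the interval by one if its length is odd, and drop $O(1)$ corner vertices.
\end{proof}

\subsection{Labelling most of the tree}

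Delete $U$ and the labelled vertices outside $S$. In the remaining forest, enlarge $S$ to a closed set whose removal leaves components of order at most $K$. Then add every vertex with two neighbours in this set. The resulting $O(s/k)$ vertices are the \emph{anchors}, and the remaining components are the \emph{pieces}. Each vertex of a piece has at most one anchor neighbour. All but $O(\sigma n)$ pieces have exactly one edge to an anchor, and the total number of further such edges is $O(\sigma n)$. Label the new anchors greedily, top-down, with labels $-N+O(s/k)$.

We will need
\begin{equation}\label{eq:parity}
\text{the untranslated labels of the vertices of even degree have an even sum.}
\end{equation}
If a new anchor has even degree, choose its parity so that this holds for the vertices labelled so far. If a vertex of even degree is still unlabelled, we keep one such vertex back, by omitting its piece or not using it as a corner vertex. It will be labelled in Step 2 or Step 4 below, where parity can be chosen freely. By Lemma~\ref{lem:corner}(iv), this ensures \eqref{eq:parity}.

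\step{An idealised labelling.} Put $q=N/20$. Root each piece at a neighbour of an anchor, if it has one. A piece in \emph{position} $u$ has its vertices at $u$ or $-u$, according to the parity of their distance from the root. All anchors are at $-N$. If positions are uniform on $[-N,N]$, then the labels have density $1+O(\sigma)$ on $[-N,N]$. So do the differences on $[0,2N]$, since both $2|u|$ and $u+N$ are uniform.

We make two changes. First, either the pieces of order $2$ or those of order at least $3$ contain $\beta n\ge\epsilon n/3$ vertices. For these pieces, multiply the uniform distribution by $1+\theta/\beta$ and subtract $\theta/\beta$ times the uniform distribution on $[-10q,0]$ in the first case, or on $[-10q,10q]$ in the second. Second, the parents in pieces of special leaves have density at least $\epsilon/3$ everywhere. \emph{Withhold} these leaves at random, with probability depending on the label of the parent, so that the parents of withheld leaves have constant density $\theta$.

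Measure in units of $10q$, and write $\mathcal U[a,b]$ for a uniform distribution. Up to densities $O(\sigma)$, the two changes leave uncovered a mass $2\theta N$ of labels, distributed as $\mathcal U[-1,1]$, and the same mass of differences. In the first case the differences are distributed as $\frac12\mathcal U[0,2]+\frac12\mathcal U[1,2]$. In the second they are distributed as $(1-\alpha)\mathcal U[0,2]+\alpha\,\mathcal U[1,3]$, where $\alpha\le1/3$ is the proportion of root edges.

The withheld leaves can fill this space. Consider the following distributions of a parent label $p$ and a leaf label $l$. Here $t$ is uniform on $[0,1]$, and the pair is then multiplied by a random sign. In each of them $l$ is uniform on $[-1,1]$.
\[
\begin{array}{c|c|c|c}
&(p,l)&|p|&|p-l|\\\hline
H&\text{density proportional to }\max(|p|,|l|,|p-l|)\text{ where this is }\le1&\mathcal U[0,1]&\mathcal U[0,1]\\
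L_1&(1+t,\,2t-1)&\mathcal U[1,2]&\mathcal U[1,2]\\
L_2&(t,\,-t)&\mathcal U[0,1]&\mathcal U[0,2]\\
L_3&(1+t,\,-t)&\mathcal U[1,2]&\mathcal U[1,3]\\
L_4&(2-2t,\,-t)&\mathcal U[0,2]&\mathcal U[1,2]
\end{array}
\]
The mixtures $\frac14(H+L_1)+\frac12L_4$ and $(\frac12-\alpha)(H+L_1)+\alpha(L_2+L_3)$ have the required marginals in the two cases. Each withheld leaf takes its label from the mixture, conditioned on the label of its parent.

Finally we remove two parts of the mixture, leaving the corresponding leaves unlabelled. Put
\[
P=[-q,7q],\qquad Y=[-7q,q],\qquad Z=[2q,10q].
\]
From $H$ we remove a copy of the hexagon density on $p\in P$, $l\in Y$, $p-l\in Z$, with marginal densities $\theta_1=\theta/100$. This is possible because $H$ has weight at least $1/6$ and $p-l\ge2q$ on this hexagon. From $L_1$ we remove a fraction $\theta'$ of the part with $|p|\ge18q$. Its differences are at most $12q$.

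\step{An actual labelling.} Put $w=\sigma s$. Each piece chooses its position and withheld leaves as above. Each of its vertices then chooses uniformly among the free labels within $w$ of its ideal label. Call the labels and differences within $10w$ of a multiple of $q$ the \emph{margin}. A withheld leaf that would use the margin stays unlabelled. We discard the outcome if any other label or difference of the piece lies in the margin, or if it has a repeated label or difference.

Only $O(s/k)=O(\sigma w)$ labels of $[-N,N]$ are used so far, and all used differences up to $2N$ lie in the margin. The ideal densities are constant between consecutive multiples of $q$. So each label and difference is used an expected number of times that is at most $1+O(\sigma)$ times its ideal density. Apart from $O(w)$ exceptions, the two agree to within a factor $1+O(\sigma)$. The same holds separately for each role that we distinguish below. Multiply all probabilities by $1-C\sigma$, for a suitable constant $C$, so that no ideal density is exceeded.

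Regard each outcome as a weighted edge, consisting of the piece and the labels and differences it uses. Any two labels of a piece are close to independent on the scale $w$, so all codegrees are $o(1)$, with one exception. The label $x$ and the difference $x-a$ have codegree up to $O(\deg(v)/w)$ if an anchor $v$ has label $a$.

To deal with this, choose $c_2\ll c_1$ by the pigeonhole principle so that the vertices with degrees in $(c_2n,c_1n)$ have total degree at most $w/K$, and omit the pieces adjacent to them. Let $a_1,\dots,a_r$, where $r\le2/c_1$, be the labels of the anchors of degree at least $c_1n$. Outside the margin, join each label $x$ to the differences $x-a_i$. Balls in this graph grow polynomially. By repeatedly removing a ball with a small boundary, we can delete at most $w/K$ edges so that the components have size bounded in terms of $c_1$ and the earlier constants. These components are our blocks. Discard outcomes that use a deleted edge as an edge to the corresponding anchor.

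No block crosses the margin, so the ideal density $\pi_i$ of neighbours of the $i$th anchor is constant on a block. Independently for each block, assign it to the $i$th anchor with probability $\pi_i$, and otherwise call it \emph{open}. An assigned block is used only for edges to its anchor. For such an edge we colour the label with $i$ and drop the difference from the hypergraph, since no other edge can use it. Within open blocks we colour independently, with the conditional probabilities required by Lemma~\ref{lem:colour}.

The other colours record the following roles. A \emph{port} is the label of the parent of an unlabelled special leaf. A labelled special leaf of a piece is \emph{movable} if it was not withheld, and \emph{standard} if in addition its parent has a positive label. A movable leaf with label $x$ has a parent within $2w$ of $-x$. Apart from $O(w)$ exceptions:
\begin{enumerate}
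\item[(P1)] each label in $[-N,N]$ is assigned to a movable leaf, and each difference in $[1,2N]$ to a standard leaf, with probability at least $\epsilon/20$;
\item[(P2)] each label in $[18q,20q]$ is a port with probability $\Omega(\theta')$;
\item[(P3)] ports, free labels and free differences have probability $\theta_1+O(\theta')$ on $P$, $Y$ and $Z$ respectively, and $O(\theta')$ elsewhere; a difference above $13q$ is free with probability $O(\sigma)$.
\end{enumerate}

Lemma~\ref{lem:colour}, with error at most $w/K$, now extends our partial labelling to all but $O(\sigma n)$ vertices of the pieces, apart from the leaves we chose not to label. The lower bounds in (P1)--(P3) come from open blocks, so they are positively correlated for distinct elements. By McDiarmid's inequality we may assume that each of the polynomially many counts used below is within $O(w)$ of its expectation. (For counts involving up to $D$ differences the error is $O(Dw)$.)

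\subsection{Completing the labelling}

To \emph{evict} a movable leaf is to remove its label. This frees a label and a difference, and creates a port. Each operation below spoils boundedly many choices for each later one.

\step{Step 1.} Give a difference $d\le2N$ the \emph{depth} $t=2N-d+s$. There are $O(\sigma t)$ free differences above $13q$ of depth at most $t$. We treat them in order of increasing depth, beginning with those of depth $t\le2s$. At least $s/3$ corner vertices have a neighbour whose label $p$ satisfies $|p|\ge N+s/4$. By (P1), for $\Omega(s)$ of them the label $x$ at distance $d$ from $p$ belongs to a movable leaf. Evict that leaf and give $x$ to the corner vertex. This uses $d$ and frees a difference of at most $2(d-N-s/4)+2w$, whose depth is at least $5t/4$. There are $O(\sigma s)$ such operations.

\step{Step 2.} We can label a vertex whose labelled neighbours have labels $a_1,\dots,a_j$ as follows. Choose a free label $y\in[-q,q]$, of either parity, for which each $|y-a_i|$ belongs to a standard leaf, and evict these leaves. There are $\Omega((\epsilon/20)^jn)$ choices, and no difference is left free by the operation. Since $\delta\ll1/D$, we can label all of $U$ in this way. Only leaves with labels of absolute value at most $11q$ are evicted.

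\step{Step 3.} Return to the free differences. If $d>25q$ has depth $t>2s$, choose a port $p\in[N-t/10,N]$ such that $p-d$ belongs to a movable leaf. Evict that leaf and give its label to the leaf at $p$. The difference freed again has depth at least $5t/4$. Hence the number of operations up to depth $t$ is $O(\sigma t)$, while (P1) and (P2) provide $\Omega(\theta't)$ choices. (The evictions of Step 2 matter only when $t\ge8q$.) If $13q<d\le25q$, do the same with a port in $[18.75q,19.25q]$. The difference freed is then below $13q$.

\step{Step 4.} Label all remaining vertices other than special leaves, top-down, by the operation of Step 2. There are $O(\sigma n)$ of them, and each has at most three labelled neighbours when it is reached.

\step{Step 5.} For each port $p\notin[-4q,10q]$, label its leaf by the operation of Step 2, taking $y$ with the sign of $p$ and $q/2\le|y|\le q$. The evicted leaf has difference at most $19.6q$, so the new port lies in $[0,10q]$ and the new free label in $[-10q,0]$. Symmetrically, use each free label outside $[-10q,4q]$ with a port of absolute value between $q/2$ and $q$. This takes $O(\theta'n)$ operations.

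\step{Step 6.} Let $\Sigma$ be the sum of the ports, minus the sum of the free labels, minus the sum of the free differences. By (P3), $\Sigma=O(\theta'n^2)$. In any bijective labelling the differences sum, modulo $2$, to the sum of the labels of the vertices of odd degree. So \eqref{eq:parity} says that $\Sigma$ is even.

Evicting a movable leaf with label in $[q,3q]$ lowers $\Sigma$ by twice its difference. Do this until $\Sigma\le-20q$. Evicting a standard leaf does not change $\Sigma$. If it has difference $d\in[q/2,q]$, we can then choose a port $p\in[-q,0]$ with $p+d$ free, and give that label to its leaf. This raises $\Sigma$ by $2d$. By (P1), every integer in $[1.2q,1.8q]$ is the sum of two such differences in $\Omega(n)$ ways. So $O(\theta'n)$ operations make $\Sigma=0$.

\step{Step 7.} The ports, free labels and free differences are equal in number. Map them to $p-3q$, $-l-3q$ and $6q-d$ respectively, and put $m=4q$. All images lie in $[-7m/4,7m/4]$. Only $O(\theta'n)$ lie outside $[-m,m]$, and we cover these greedily. Conditions (H1) and (H2), with density $\theta_1$, follow from (P3). The bound on $b$ in (H2) ensures that we never ask for the same label to be both free and a port, except for $O(1)$ values of $t$. Condition (H3) is $\Sigma=0$. Theorem~\ref{thm:hex} gives a partition into triples with $p-l=d$, which labels the remaining leaves. This proves Theorem~\ref{thm:many}. \qed

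\section{Bands}\label{sec:band}

From now on we consider a sequence of trees, and asymptotic notation refers to this sequence. Fix two disjoint intervals of labels: $\{\alpha+x:0\le x<a\}$ and, above it, $\{\beta-y:0\le y<b\}$. We call $x$ and $y$ \emph{coordinates}. An edge between the two intervals has \emph{sum} $x+y$, which determines its difference. Given also an integer $m$, a \emph{band labelling} is a partial labelling in which
\begin{itemize}
\item every free label is a $y$-coordinate;
\item every free difference is less than $m$, or corresponds to a sum in $[0,a+b-m)$;
\item every unlabelled vertex has degree two, and its neighbours have coordinates $x$ and $x+1$ for some $x$, called its \emph{slot}.
\end{itemize}
Let $X$ be the set of slots, $Y$ the set of free $y$-coordinates, and $Z$ the set of free sums in $[0,a+b-m)$. A labelled vertex is \emph{plain} if it has degree two and both its neighbours are unlabelled. The \emph{defects} are the $x$-coordinates of vertices that are not plain, the used $y$-coordinates, and the used sums in $[0,a+b-m)$. The \emph{position} of a coordinate is its value, and that of a sum $z$ is $z/2$.

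The room available at position $t$ is measured by
\begin{align}
F(t)&=\sum_{x\in X}(t-x-\tfrac12)_++\sum_{y\in Y}(t-y)_+-\sum_{z\in Z}(t-\tfrac z2)_+\notag\\
&=\sum_{z\notin Z}(t-\tfrac z2)_+-\sum_{x\notin X}(t-x-\tfrac12)_+-\sum_{y\notin Y}(t-y)_+,\label{eq:F}
\end{align}
where the last three sums run over non-negative integers.

\begin{proposition}\label{prop:band}
Let $h\to\infty$, $L\ge4h$ and $m=L/(\gamma h)+O(1)$. Suppose that $T$ has a band labelling with $a,b=L+O(L/h)$ in which
\begin{enumerate}
\item[(B1)] below position $3h/2$ every $x$ is a slot, every $y$ is free, and the only used sums are $2h$ and $2h+1$;
\item[(B2)] for $t\ge h$ there are $O(t/h)$ defects in $[0,t]$;
\item[(B3)] $F(t)=\Omega(t^2/h)$ for $1.1h\le t\le L$;
\item[(B4)] the number of free differences below $m$ is $m-O(L/h)$ and is divisible by $4$;
\item[(B5)] some leaf has a coordinate, and its edge has a sum at least $4h$.
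\end{enumerate}
If the constant $\gamma>0$ is small enough in terms of the implied constants, then $T$ is eventually graceful.
\end{proposition}

\begin{proof}
We will exchange the labels of plain vertices, after which some unlabelled vertices no longer have consecutive neighbours. To \emph{tidy} such a vertex is to give it, greedily, a nearby $y$-coordinate for which both sums are free. Let $\Sigma$ be the sum, over the unlabelled vertices, of the coordinates of their neighbours, plus $2\sum_Yy-\sum_Zz$. It is unchanged by exchanging plain vertices, and by giving an unlabelled vertex a $y$-coordinate. For large $t$,
\begin{equation}\label{eq:large}
F(t)=t(|X|+|Y|-|Z|)-\Sigma/2.
\end{equation}

\step{Step 1: the small differences.} Split the free differences below $m$ into quadruples $d_1,\dots,d_4$. We use each quadruple as follows. Choose an unlabelled vertex $v$ with plain neighbours, and another plain vertex $v'$. By exchanges, move the neighbours of $v$ to $x=u+d_1$ and $x=u+d_2$, and move $v'$ to $x=u$. Now give $v$ the coordinate $x=u$. Give $v'$ the coordinate $y=u'$, and give its two neighbours $y=u'+d_3$ and $y=u'+d_4$. Then tidy. This uses the four differences, and lowers $\Sigma$ by $4(u+u')+d_1+\dots+d_4$. If $u+u'$ is prescribed, we can still vary $u$, $v$ and $v'$ independently, so all conflicts can be avoided with choices in a range of length $O(m)$.

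Moving the leaf in (B5) by $j$ changes $\Sigma$ by $-j$. (If it has an $x$-coordinate, we exchange it with a plain vertex and tidy.) So we first move it slightly, to make $\Sigma$ congruent modulo $4$ to the sum of the small free differences. We then prescribe the values $u+u'$, all equal to within $1$, so that we finish with $\Sigma=0$. By \eqref{eq:large}, the operations take place at positions $L-\rho+O(m)$, where $\rho=\Theta(F(L)/m)=\Theta(\gamma L)$.

Now $|Z|=2|X|=2|Y|$ and $\Sigma=0$, so $F$ can equally be computed from the right-hand end. There the last $m$ sums are absent, and there are only $O(\gamma m)$ defects in the last $2\rho/3$ positions. Thus $F(L-\tau)=(1+O(\gamma))m\tau$ for $m/\gamma\le\tau\le\rho/2$. Properties (B1)--(B3) still hold up to position $L-\rho/2$, with constants depending on $\gamma$.

\step{Step 2: pairing the sums.} A \emph{domino} is a set $\{2w,2w+1\}$, which we identify with $w$. A free sum is \emph{single} if the other sum in its domino is not in $Z$. We will remove all singles.

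Exchange the plain vertices at $c$ and $c+\delta$. This gives four unlabelled vertices, two with neighbours at distance $\delta+1$ and two with neighbours at distance $\delta-1$. Each can be labelled so as to cover any two sums at that distance. Two of them can \emph{cancel}, by covering two whole dominoes:
\begin{align*}
&\{2u,2u+\delta-1\}\text{ and }\{2u+1,2u+\delta\}&&\text{if $\delta$ is odd},\\
&\{2u,2u+\delta+1\}\text{ and }\{2u+1,2u+\delta\}&&\text{if $\delta$ is even}.
\end{align*}
The other two can \emph{link} an even sum $2i$ to an odd sum $2j+1$, when $|i-j|\ge10$, using the domino $w=\lceil(i+j)/2\rceil$. If $i+j$ is even, take $\delta=|i-j|-1$ and cover $\{2i,2w\}$ and $\{2w+1,2j+1\}$. If $i+j$ is odd, take $\delta=|j-i+1|$ and cover $\{2i,2w+1\}$ and $\{2w,2j+1\}$. The parameters $c$ and $u$ are free, and we take them near $\min(i,j)$. The four vertices can be assigned so that their $y$-coordinates are distinct functions of $c$ and $u$. To avoid depending on one particular $w$, we always use three links in succession, through two free dominoes of our choice. In this way any even sum and any odd sum can be covered together, at the cost of $O(1)$ whole dominoes.

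Alternatively, with $\delta$ odd, the two vertices that do not cancel can cover four sums of the same parity from four free dominoes. This creates four singles of the other parity.

Divide $[3h/2,L-\rho/2]$ into cells, the cell at $t$ having length about $th^{-1/3}$. Let the positions beyond $L-\rho/2$ form one final cell. Go through the cells in order. In each, create singles until the numbers of even and odd ones differ by at most three, and link them in pairs. Link each of the remaining singles to one half of a free domino in the next cell, whose other half becomes single. Since $\Sigma=0$, the number of odd sums in $Z$ has the parity of $|X|$. Hence the total numbers of even and odd singles are congruent modulo $4$, and none is left at the end. There are always enough choices: each cell is much longer than the number of defects near it, and in the final cell the parameters have ranges of length at least $m/10$.

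Let $W$ be the set of free dominoes. Now $|X|=|Y|=|W|$ and $\sum_Xx+\sum_Yy=2\sum_Ww$. In particular the numbers of odd elements of $X$ and of $Y$ differ by an even number, which we now make zero. A link with $i+j$ even removes two even and two odd slots. The cancelling vertices get $y$-coordinates of the parity of $c+1$. The other two get $y$-coordinates of a common parity, which changes if we interchange their roles. So we can alter the discrepancy by $0$ or $\pm2$ at will. We do this as often as needed by linking the two halves of free dominoes near $L/2$, within a range proportional to the number of defects.

Each operation in this step changes $F$ only on the interval that it spans, and by at most a constant times the length of that interval. So $F$ changes by $o(t^2/h)$ before the final cell. The final cell still has $O(\gamma m)$ defects. For $1.1h\le t\le L-\rho/2$, the number $d(t)$ of defects in $[0,2t]$ satisfies
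\begin{equation}\label{eq:d}
d(t)=O_\gamma\bigl(t/h+h^{1/3}\log(2+t/h)\bigr)=o\bigl(\sqrt{F(t)}\bigr).
\end{equation}

\step{Step 3: a chain of matchings.} It remains to partition $X$, $Y$ and $W$ into triples with $x+y=2w$. The vertex in slot $x$ can then be labelled $y$, covering the domino $w$.

For $w<h$ take $x=y=w$. The domino $h$ is absent. For $j=1,2,\dots$ put $c_j=h+2j^2-3j+2$ and $k_j=2j-2$, and let
\[
X_j=Y_j=\{c_j+2i:|i|\le k_j\},\qquad W_j=\{c_j+i:|i|\le k_j\}.
\]
The sets $X_j$ tile the integers from $h$ onwards, and the sets $W_j$ tile those from $h+1$ onwards. Each group $(X_j,Y_j,W_j)$ has a perfect matching. Indeed, the triples $(i,i+k,2i+k)$ for $-k\le i\le0$ and $(i,i-k-1,2i-k-1)$ for $0<i\le k$ use each element of $[-k,k]$ once in each coordinate. We use these groups up to position $1.2h$.

We continue in the same pattern, with cut points $u_j$ to be chosen. Let $X_j$ consist of the slots in $(u_{j-2},u_j]$ of one parity, alternating with $j$. Let $Y_j$ consist of the next $|X_j|$ elements of $Y$ of that parity, and $W_j$ of the next $|X_j|$ elements of $W$. Write $t_j=(u_j+u_{j-1})/2$ and $D_j=(u_j-u_{j-1})/2$, and let
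\[
E_j=\sum_{i\le j}\Bigl(\sum_{X_i}x+\sum_{Y_i}y-2\sum_{W_i}w\Bigr).
\]
Up to errors $O(d(t_j))$, the first $j$ groups take $W$ as far as $t_j$. They take one parity class of $X$ and of $Y$ as far as $t_j+D_j$, and the other as far as $t_j-D_j$. Comparing with the definition of $F$ gives
\[
E_j=D_j^2-F(t_j)+O\bigl(d(t_j)(D_j+d(t_j))\bigr).
\]

Fix a small absolute constant $\eta_1$, with $\gamma\ll\eta_1$. In the final cell, put the last two cuts at the right-hand end, and the others at distances $(1+\eta_1)i(i+1)m$ from it, for $i=1,2,\dots$. At the $i$th junction from the right we have $D=(1+\eta_1)im$, and there are about $N'=(1+\eta_1)i^2m$ slots beyond the junction. Computing from the right, where $m/2$ dominoes are absent, gives
\[
E=D^2-mN'+O(\gamma D^2)=\Theta(\eta_1D^2).
\]
Between position $1.2h$ and the final cell, choose the cuts so that
\[
1+\eta_1/2\le D_j^2/F(t_j)\le1+2\eta_1.
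\]
By \eqref{eq:d}, $F$ changes by a factor $1+o(1)$ in each step, and the number of steps tends to infinity. So this tolerance lets us meet the cuts in the final cell exactly, with the correct parity. At every junction after the explicit groups, $E_j$ is now even, positive and $\Theta(\eta_1D_j^2)$.

Exchanging $w\in W_j$ with $w'\in W_{j+1}$ lowers $E_j$ by $2(w'-w)$ and leaves every other $E_i$ unchanged. With $O(\eta_1D_j)$ exchanges within $D_j/5$ of the junction, we make every $E_j$ zero. Now translate each group, halve its $x$- and $y$-coordinates, and negate its dominoes. The three resulting sets satisfy (H3). Each differs from a common interval in an $O(\eta_1)$ proportion of its elements, and lies within $7/4$ times that interval. The groups have size at least $\min(m,\sqrt h/10)$, which is large. So Theorem~\ref{thm:hex}, with $\theta=1$, gives each group a perfect matching.
\end{proof}

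\section{Few support vertices}\label{sec:few}

We now construct band labellings. A \emph{bare path} is a path whose vertices all have degree two in $T$. Let $A$ and $B$ be the vertex classes of $T$. Broadly speaking, $A$ receives $x$-coordinates and $B$ receives $y$-coordinates. The source of room in \eqref{eq:F} is an edge whose sum has an earlier position than the coordinate of the child.

\subsection{Few leaves}

\begin{theorem}\label{thm:fewleaves}
Trees with $n$ edges and $o(n)$ leaves are eventually graceful.
\end{theorem}

\begin{proof}
Paths are graceful, so assume that $T$ has a \emph{branch vertex}, one of degree at least three. Mark the edges that meet branch vertices. There are $\lambda n\ge3$ of them, where $\lambda=o(1)$.

\step{Nested subtrees.} A subtree $S$ with $s$ edges is the edge-disjoint union of two subtrees that share a vertex and have at least $s/3$ edges each. Their densities of marked edges lie on opposite sides of the density in $S$. We can deform one into the other by adding and removing single edges, keeping the shared vertex and keeping between $0.3s$ and $0.7s$ edges. Some subtree along the way has its proportional share of marked edges, to within one.

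Iterate this while there are at least $C/\lambda$ edges, for a large constant $C$. The errors in density form a geometric series. Keeping only some of the subtrees, we obtain $T_0\subset\dots\subset T_r=T$ with $e(T_0)=\Theta(1/\lambda)$ and $100\le e(T_{i+1})/e(T_i)\le400$. The number $\mu_i$ of marked edges in $T_i$ is within $10\%$ of $\lambda e(T_i)$.

Fix three edges at each branch vertex of $T$, and add them to each $T_i$ that contains that vertex. After this single enlargement, $T_i$ has between $\mu_i/3$ and $9\mu_i$ leaves. So at least $\mu_i/5$ leaves of $T_i$ lie outside $T_{i-1}$.

As $\mu_0=O(1)$, some branch vertex $v_0$ of $T_0$ is followed in $T_0$ by a bare path with $10h$ vertices, where $h=\Theta(1/\lambda)$. Root $T$ at $v_0\in A$. Let $v',v''$ be two other neighbours of $v_0$ in $T_0$.

\step{An ordering.} Put $T_i=T$ for $i>r$ and $T_i=\emptyset$ for $i<0$. Let $S_i$ consist of $T_{i-2}$ and the non-leaves of $T_i$. List the vertices other than $v',v''$ as $v_0,v_1,\dots$, beginning with the bare path and then taking the sets $S_i\setminus S_{i-1}$ in turn, each in depth-first order. Give $v_j$ the \emph{ideal position} $j/2$, and give $v',v''$ the ideal position $2h$. Parents come before their children.

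Call $v_j$ a \emph{break} if its parent is not $v_{j-1}$. The \emph{exceptional} vertices are $v',v''$, the vertices of degree other than two, the breaks and their predecessors, and all neighbours of any of these that lie in $A$. Each $S_i$ has $O(\mu_i)$ leaves and $O(\mu_i)$ vertices of degree other than two in $T$. So there are $O(1+j/h)$ exceptional vertices among the first $j$.

\step{The labelling.} Take $\alpha=0$, $\beta=n$, $a=|A|$, $b=|B|$ and $L=n/2$, and choose $m\equiv1\pmod4$. Give $v_0$ the coordinate $x=0$, and give $v',v''$ the coordinates $y=2h,2h+1$. Label the other exceptional vertices greedily in order. Each has at most one labelled neighbour when it is reached, so $v_j$ can be placed within $O(1+j/h)$ of its ideal position. Near the right-hand end we move it by a further $O(m)$, to keep its sum below $a+b-m$.

Give the remaining vertices of $A$ the remaining $x$-coordinates, in order. These are also within $O(1+j/h)$ of their ideal positions. Tidy each unlabelled vertex whose parent and child are not at $x$ and $x+1$ for some $x$. We obtain a band labelling satisfying (B1), (B2) and (B4). As $T$ has at least three leaves, (B5) also holds.

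It remains to check (B3). Let $p(v)$ be the ideal position of $v$, and let $v^-$ be its parent. Each labelled edge $v^-v$ accounts for one used sum. It also accounts for the used $y$-coordinate of $v$, or the missing slot just before $v$. So \eqref{eq:F} gives
\[
F(t)=\sum_v\Bigl[\Bigl(t-\frac{p(v)+p(v^-)}2\Bigr)_+-(t-p(v))_+\Bigr]+o(t^2/h),
\]
where the sum is over $v'$, $v''$ and the breaks. Every term is non-negative, and equals $(p(v)-p(v^-))/2$ once $t\ge p(v)$. The terms for $v'$ and $v''$ give (B3) as long as $t/h$ is bounded.

For larger $t$, take $1\le i<r$. From each leaf of $T_i$ outside $T_{i-1}$, follow a descending path to a leaf of $T_{i+2}$, and extend it upwards by one edge. These $\Omega(\mu_i)$ paths are edge-disjoint. Each begins in $S_i$ and ends in $S_{i+4}\setminus S_{i+1}$, so the ideal position increases by $\Omega(e(T_i))$ along it. The edges that do not end at breaks contribute only $O(e(T_i))$ to these increases in total. Once $\mu_i$ is a large constant, it follows that $F(t)=\Omega(\mu_ie(T_i))$ whenever $S_{i+4}$ is complete by position $t$. Taking the largest such $i$ gives (B3), and Proposition~\ref{prop:band} applies.
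\end{proof}

\subsection{Large stars}\label{sec:stars}

\begin{theorem}\label{thm:stars}
Trees with $n$ edges, $\Omega(n)$ leaves, $\Omega(n)$ non-leaves and $o(n)$ support vertices are eventually graceful.
\end{theorem}

Most leaves will be placed in an interval between the two halves of the band. A few will be spread along the band to create room.

\begin{proof}
Choose $\omega\to\infty$ with $\omega\le n^{1/10}$ such that there are at most $n/\omega^{10}$ support vertices. Call a vertex \emph{small} if it has at most $n/\omega$ leaves. If the small vertices have at least $n/\omega^2$ leaves in total, let the \emph{hubs} be the vertices with at least $\omega^3$ leaves. In this case choose a set of small hubs with between $n/(2\omega^2)$ and $2n/\omega$ leaves in total, and call them \emph{outer}. Otherwise let the hubs be the vertices that are not small.

In either case let $v_0\in A$ be a hub nearest to a longest bare path, and call it outer too. Let $u,u'$ be the next two vertices on the way from $v_0$ to the middle of that path. They are not hubs. The hub $v_0$ \emph{sheds} half of its leaves, or $n/(2\omega)$ of them if that is fewer. The other outer hubs shed all their leaves. Let $M$ be the number of shed leaves, so that $M=\Omega(n/\omega^2)$ and $M=O(n/\omega)$. The non-hubs have $o(M)$ leaves. The hubs that are not outer are \emph{central}.

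In each maximal bare path with at least $\omega^3$ vertices, take a subpath that begins and ends in $A$ and omits between four and six vertices at each end. These are the \emph{runs}, and the vertices adjacent to their ends are \emph{connectors}. The \emph{core} consists of all other vertices except leaves of hubs. We also add to it one leaf of each central hub that has an odd number of leaves. The core has $R=o(M)$ vertices.

If the central hubs in $A$, or those in $B$, have only $O(R)$ leaves, we stop calling them hubs and add their leaves to the core. Doing this at most twice and passing to a subsequence, we may assume that each class has either no central hubs, or central hub leaves whose number divided by $R$ tends to infinity.

Let $V$ be a large even multiple of $R$. For each class that has central hubs we do two things. We set aside $V$ well separated bare paths of four vertices, each beginning in $A$, taken from as few runs as possible. We also note that $V$ leaves of those hubs will later be moved into the band.

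The labels, from the bottom, are now allotted as follows:
\begin{itemize}
\item $v_0$, regarded as having $x=-1$;
\item $a$ labels with $x$-coordinates;
\item an interval $\mathcal C$, with one label for each leaf of a central hub outside the core and $V$ more for each class with central hubs;
\item $b$ labels with $y$-coordinates;
\item $u$ and the unshed leaves of $v_0$, regarded as having negative $y$-coordinates.
\end{itemize}
The middle two vertices of each path set aside will go into $\mathcal C$. All vertices not otherwise accounted for go into the band, on the side given by their class. This determines $a$ and $b$. Put $L=(a+b)/2=\Theta(n)$ and $h=\lfloor L/(10M)\rfloor$, so that $h\to\infty$ and $h=O(\omega^2)$.

\step{The core and the shed leaves.} Give $u$ the coordinate $y=-10h$ and $u'$ the coordinate $x=10h-1$. The edges from $v_0$ to negative coordinates cover all sums up to $-2$, and $uu'$ covers $-1$.

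Fix a top-down order from $v_0$, and number the shed leaves $1,\dots,M$ in the order of their hubs. Label the rest of the core greedily in this order. If the $j$th outer hub has first shed leaf $i$, give it a coordinate $ih+O(j)$. All other core vertices get coordinates $a-m+O(R)$ or $b-m+O(R)$. For central hubs we make these congruent to $a-m$ or $b-m$ modulo $2$. We make the sum of the edge from a vertex to its parent divisible by $5$ exactly when the vertex is an outer hub. This ensures that the $j$th outer hub has only $O(j)$ conflicts.

Label the first two shed leaves so that their sums are $2h$ and $2h+1$. Give the $i$th shed leaf, for $i\ge3$, a coordinate $2ih+O(i)$.

\step{The central interval.} Let $l_0$ and $g_0$ be the labels with $x=a-m$ and $y=b-m$. They are symmetric about the centre of $\mathcal C$. Let $l_1<\dots<l_p$ and $g_1<\dots<g_{p'}$ be the labels of the central hubs in $A$ and in $B$. Write the sequence
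\[
l_0,\ g_0,\ l_1,\ g_0,\ l_2,\ \dots,\ g_0,\ l_p,\ g_0,\ l_0,\ g_1,\ l_0,\ g_2,\ \dots,\ l_0,\ g_{p'}
\]
as $c_0,c_1,\dots$, ending it at $l_p$ if $p'=0$. Choose intervals $\mathcal C=\mathcal C_1\supseteq\mathcal C_2\supseteq\cdots$ with $\mathcal C_i$ symmetric about $(c_{i-1}+c_i)/2$. Allot $\mathcal C_i\setminus\mathcal C_{i+1}$ to $c_i$, and allot the whole of the last interval to the last term.

The size of $\mathcal C_i\setminus\mathcal C_{i+1}$ can be any even number that is at least $|c_{i+1}-c_{i-1}|$. So each hub can be allotted exactly as many labels as it has leaves outside the core. The occurrences of $g_0$, and those of $l_0$, need only $O(R)$ labels in total. We give $V$ labels to $g_0$ if $p>0$ and $V$ labels to $l_0$ if $p'>0$. Call these labels \emph{virtual}.

The distances from $\mathcal C_i$ to $c_i$ are the same as those from $\mathcal C_i$ to $c_{i-1}$. By induction, the distances from the labels of $\mathcal C$ to their owners are therefore exactly those from $\mathcal C$ to $l_0$, namely $m,\dots,m+|\mathcal C|-1$. These are the differences lying between the small differences and those given by sums below $a+b-m$.

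Put the leaves of the central hubs on their allotted labels. Let $c$ be a virtual label of $g_0$. Choose a nearby label $c'$ held by a leaf of some hub $l_i$, and remove that leaf. Label one of the paths set aside with
\[
l_i+c-c',\qquad c,\qquad c',\qquad g_0+c'-c.
\]
Its differences are $c'-l_i$, $|c-c'|$ and $g_0-c$. So it uses the two labels of $\mathcal C$, the two differences allotted to them, and one small difference.

For any constant $C$, there are at least $CV$ choices of $c'$ within distance $O(CV)$ of $c$. As $c'$ moves, both $c-c'$ and $g_0+c'-c$ take distinct values. The label $l_i+c-c'$ moves in unit steps, apart from jumps of total size $O(R)$. Only $O(V)$ values must be avoided, so some choice succeeds. Treat the virtual labels of $l_0$ symmetrically, using leaves of the hubs $g_i$. We choose $m$ so that the number of small differences left free is divisible by $4$.

Label the removed leaves greedily, with coordinates $a-m+O(V)$ or $b-m+O(V)$. Do the same for the vertices between the paths set aside, and for any remnant of a run that is shorter than $\omega^3/2$.

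\step{The runs.} Give the vertices of $A$ in the remaining runs the remaining $x$-coordinates, run by run and in order along each run. Label the connectors, and any other unlabelled neighbours of the ends of these runs, greedily near $y=b-m$. Tidy the vertices whose neighbours are not consecutive. This gives a band labelling satisfying (B1), (B4) and (B5).

The shed leaves create $O(t/h)$ defects in $[0,t]$. By \eqref{eq:F}, and allowing for the tidying they cause, each contributes a non-negative amount to $F(t)$, up to a total error of $o(t^2/h)$. The $i$th contributes $\Omega(ih)$ once $t$ is past its coordinate. Together they contribute $\Omega(t^2/h)$ for $t\ge1.1h$.

The vertex $u'$ costs at most $(t-10h)_++o(t^2/h)$, which is less than half of this contribution. The ends of runs and the outer hubs create only $o(t/h)$ further defects in $[1,t]$, since runs have length $\Omega(\omega^3)$ and each outer hub sheds $\Omega(\omega^3)$ leaves. The remaining $o(M)$ defects have positions at least $L/3$. Each defect costs at most $t$. So (B2) and (B3) hold, and Proposition~\ref{prop:band} applies.
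\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that there are infinitely many counterexamples for some $\epsilon$. Pass to a sequence along which the proportions of leaves and of support vertices both converge. If the proportion of support vertices has a positive limit, we contradict Theorem~\ref{thm:many}. Otherwise we contradict Theorem~\ref{thm:fewleaves} or Theorem~\ref{thm:stars}, according to whether the proportion of leaves tends to zero.
\end{proof}

Theorem~\ref{thm:all} leaves at most finitely many trees undecided. Our proof gives no useful bound on their size, so the conjecture for all $n$ remains open. Can the threshold be brought within the reach of computation?

\end{document}
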